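# Matrix Denoising with Arbitrary Noise: A Log-Determinant Formula and Optimal Spectral Methods

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the fundamental limits of estimating a rank-1 signal with Gaussian factors in additive noise that need not be Gaussian, independent or rotationally invariant. So far, exact results have been obtained one noise model at a time. We show that the problem is governed by a single symmetric matrix $H$, built from the gradient of the noise log-density and two partial traces of its Hessian. The mutual information is half the log-determinant of $H$ evaluated on pure noise. The minimum mean square error under arbitrarily weak side information is the Stieltjes transform of the same matrix, which also gives the exact criterion for weak recovery. These formulas hold whenever the log-density has a bounded Hessian. They also hold for *any* noise distribution plus white Gaussian noise, at all variances outside a set of vanishing measure. Evaluated on the data, $H$ yields an optimal spectral method, and a smooth approximation of the noise score suffices to construct it. The proofs use neither interpolation nor message passing. They show that the posterior is close in relative entropy to an explicit Gaussian law.

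## 1 Introduction

In matrix denoising, a low-rank signal has to be recovered from an observation corrupted by additive noise. For i.i.d. Gaussian noise this is the spiked model [16], whose Bayes-optimal error is known in the proportional regime [4, 21, 23].

Noise in applications is rarely i.i.d. Gaussian, and ignoring its structure is costly. Zhang and Mondelli [34] made this precise for Gaussian noise with row and column correlations. For Gaussian priors, they computed the free energy and the weak recovery threshold. They also showed that the best pre-processing of the data differs from whitening. Other pre-processings have been found for independent non-Gaussian entries [22, 26], for variance profiles [25] and for rotationally invariant noise [2, 3, 11]. Each derivation depends on the special structure of its model. This leaves a basic question open: given an arbitrary noise distribution, how much can be learned about the signal, and which matrix should be diagonalized?

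**Main contributions.** We answer this question for $Y=\sqrt{\gamma/n}\,uv^\top+Z$, where $u,v$ have Gaussian priors, as in the information-theoretic results of [34]. To the law of $Z$ we associate an explicit matrix-valued function $H$, see (3.2).

1. If $\rho$ is the limiting spectral distribution of $H(Z)$, then the mutual information per coordinate tends to $\frac12\int\log\lambda\,d\rho(\lambda)$. The recoverable fraction of the signal energy is $1-\int\lambda^{-1}d\rho(\lambda)$. See Theorem 4.1 and Corollary 4.2. Every noise distribution satisfies our assumptions after a generic white Gaussian perturbation, see Proposition 3.1.

2. The Bayes estimator lies asymptotically in the near-kernel of $H(Y)$, and the low eigenspaces of $H(Y)$ give a Bayes-optimal dimension reduction. If the near-kernel has dimension at most one, a rescaled eigenvector gives the Bayes estimator itself. In every case, one linear solve is Bayes-optimal in the presence of vanishing side information. See Theorem 5.1.

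3. The method needs only an approximation of the noise score. As a consequence, unknown noise parameters that carry $o(n^2)$ nats of information do not change the limits, see Corollary 5.2. We also obtain the optimal pre-processing when an unstructured row covariance is estimated from noise-only samples, a situation raised in [34].

**Proof techniques.** The posterior is not log-concave, and its log-density is an arbitrary function of $uv^\top$. Nevertheless, its score at the true signal $x=(u,v)$ is almost linear. It differs from $-H(Y)x$ by a Gaussian divergence, whose variance is small. The Gaussian logarithmic Sobolev inequality turns this into a bound in relative entropy. The argument needs a Lipschitz noise score. To remove this requirement, we prove that the score has a Lipschitz approximation whenever the Fisher information is stable under a small Gaussian perturbation.

## 2 Related work

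For i.i.d. Gaussian noise and i.i.d. priors, the limiting mutual information was established in [4, 21, 23]. Independent non-Gaussian noise reduces to this case through its Fisher information [18, 22], and the corresponding spectral method applies the score entrywise [26]. Variance profiles are studied in [5, 10, 14, 25], and coupled Gaussian views in [27, 33]. The closest work to ours is [34], which treats Gaussian noise with a separable covariance. Methods for unknown heteroscedastic noise appear in [1, 12, 19].

Dependent non-Gaussian noise has mostly been studied under rotational invariance. Replica predictions for general priors are given in [2, 3], and in [9] for rectangular matrices. Message passing algorithms for these models are developed in [8, 11]. With Gaussian priors, invariance forces the Bayes estimator to be a singular value shrinker, of the kind studied in [24]. In the symmetric model with noise potential $V$ and signal strength $\lambda$, the pre-processing of [3] is
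$$\lambda V'(x)-\lambda^2\,\mathbb E\frac{V'(x)-V'(D)}{x-D},$$
where $D$ follows the noise spectrum. This is a gradient minus a partial trace of a Hessian. Our results show that this form owes nothing to invariance. The matrix $H$ also resembles the Bethe Hessian of community detection [28].

Our tools are classical: Stein's second-order identity [6, 30], the inequalities of Gross [13] and Talagrand [31], and sup-convolution [20]. Logarithmic Sobolev inequalities are used in [17] to convert score errors into relative entropy in the context of score matching [15]. To our knowledge, no exact formula was previously available for a class of noise distributions without independence, Gaussianity or invariance.

## 3 Problem setup

We observe
$$Y=a\,uv^\top+Z\in\mathbb R^{n\times d},\qquad a=\sqrt{\gamma/n}.\tag{3.1}$$
The signal $x=(u,v)$ is a standard Gaussian vector in $\mathbb R^N$, where $N=n+d$, and it is independent of $Z$. We fix a constant $K$ such that $\gamma\le K$ and $1/K\le d/n\le K$. The letter $C$ denotes constants depending only on $K$.

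The noise has a positive $C^1$ density $e^{-V}$ and finite Fisher information
$$J(Z)=\mathbb E\|\nabla V(Z)\|_F^2 .$$
We call $\nabla V$ the score of the noise. Throughout, $W$ denotes an $n\times d$ matrix of i.i.d. $\mathcal N(0,1)$ entries, independent of everything else.

For $f\in C^2(\mathbb R^{n\times d})$, write $\partial_{ij}$ for the derivative in entry $(i,j)$. Define the partial traces of the Hessian by
$$(L^u_f)_{ik}=\sum_{j=1}^d\partial_{ij}\partial_{kj}f,\qquad (L^v_f)_{jl}=\sum_{i=1}^n\partial_{ij}\partial_{il}f .$$
The central object of this paper is the symmetric $N\times N$ matrix
$$H_f(Y)=\begin{pmatrix}I_n+a^2L^u_f(Y)&-a\nabla f(Y)\\-a\nabla f(Y)^\top&I_d+a^2L^v_f(Y)\end{pmatrix}.\tag{3.2}$$

A sequence of noise distributions is called *regular* if the following conditions hold as $n\to\infty$. The Hessian is viewed as an $nd\times nd$ matrix.

- **(R1)** $V\in C^2$ and $\nabla^2V\preceq KI$.
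- **(R2)** $\mathbb E\|\nabla^2V(Z)\|_F^2=o(n^3)$.
- **(R3)** $J(Z)-J(Z+n^{-1/10}W)=o(n^2)$.

No log-concavity or concentration is assumed. The next result, proved in Appendix A, shows that regularity is generic.

**Proposition 3.1.**

(a) *If $V\in C^2$ and $\|\nabla^2V\|_{\rm op}\le K$ everywhere, the noise is regular.*

(b) *Let $Z^0$ be any sequence of random matrices, and let $t_0\ge 1/K$. There are sets $T_n$ of Lebesgue measure at most $2n^{-1/10}/t_0$ such that $Z^0+\sqrt{t_n}\,W$ is regular whenever $t_n\in[t_0,\infty)\setminus T_n$.*

Since $K$ is arbitrary, $t_0$ can be any positive constant.

## 4 Information-theoretic limits

Let $\rho_n$ be the expected empirical spectral distribution of $H_V(Z)$. It involves only $\gamma$ and the noise. For regular noise the sequence $(\rho_n)$ is tight by Proposition 4.4 below, so it converges along subsequences.

For $s\ge0$, let $y=sx+\sqrt s\,z$ be side information, with $z\sim\mathcal N(0,I_N)$ independent of $(x,Z)$. For $s>0$, set
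$$G_s=(|H_V(Z)|+sI)^{-1},\qquad q_u(s)=1-\frac1n\sum_{i\le n}(G_s)_{ii},\qquad q_v(s)=1-\frac1d\sum_{i>n}(G_s)_{ii}.$$

**Theorem 4.1.** *Let the noise be regular and suppose that $\rho_n\to\rho$ weakly. Then $\rho$ is carried by $(0,\infty)$, it satisfies $\int\lambda^{-1}d\rho\le1$, and*
$$\lim_{n\to\infty}\frac1N I(x;Y)=\frac12\int\log\lambda\;d\rho(\lambda).\tag{4.1}$$
*Moreover, for every fixed $s>0$,*
$$\lim_{n\to\infty}\frac1N\mathbb E\big|x-\mathbb E[x\mid Y,y]\big|^2=\int\frac{d\rho(\lambda)}{\lambda+s},\tag{4.2}$$
$$\frac1{nd}\mathbb E\big\|uv^\top-\mathbb E[uv^\top\mid Y,y]\big\|_F^2=1-\mathbb E[q_u(s)q_v(s)]+o(1).\tag{4.3}$$

As $s\downarrow0$, the error in (4.2) tends to $1-q$, where
$$q=1-\int\lambda^{-1}\,d\rho(\lambda).$$
This number also has a meaning without side information. Let $\mathcal P_b$ be the set of $Y$-measurable orthogonal projectors on $\mathbb R^N$ of rank at most $bN$.

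**Corollary 4.2.** *In the setting of Theorem 4.1,*
$$\lim_{b\downarrow0}\ \limsup_{n\to\infty}\ \sup_{P\in\mathcal P_b}\frac1N\mathbb E|Px|^2=q,$$
*and the same holds with $\liminf$. Thus a positive fraction of the signal energy can be located in a subspace of vanishing relative dimension if and only if $\int\lambda^{-1}d\rho<1$. If $q=0$, every estimator has vanishing normalized correlation with $x$.*

For white Gaussian noise and $n=d$, the measure $\rho$ is the law of $1+\gamma-\sqrt\gamma\,S$, with $S$ semicircular on $[-2,2]$. Then (4.1) equals $\gamma/4$ for $\gamma\le1$ and $\frac12\log\gamma+\frac1{4\gamma}$ for $\gamma>1$. Also $q=(1-1/\gamma)_+$. These are the known values [23].

**Remark (Side information and subspaces).** In this generality, $\rho$ cannot determine the MMSE at $s=0$. Take $n=d$, $\gamma>1$ and $Z=W+S$, where $S$ is a sum of $k=\lceil\log n\rceil$ independent copies of $a\,uv^\top$. Then
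$$\nabla V(Z)=Z-\mathbb E[S\mid Z],\qquad \nabla^2V(Z)=I-\operatorname{Cov}(S\mid Z),\qquad \mathbb E\|S\|_F^4=O(k^2n^2).$$
Together with Lemma F.1, this shows that the noise is regular. Moreover, $H_V(Z)$ is within $O(k)$ of its white-noise counterpart in expected Frobenius norm. Hence $\rho$ is the same as for white noise, and $q>0$. But the $k+1$ spikes are exchangeable given $Y$, so
$$\mathbb E\|\mathbb E[uv^\top\mid Y]\|_F^2\le \frac{nd}{k+1}.$$
The data do not reveal which spike is the signal. Arbitrarily weak side information removes this ambiguity.

**Proof strategy.** The results follow from a non-asymptotic description of the posterior. For $\varepsilon\le1$, call $f\in C^2(\mathbb R^{n\times d})$ an *$\varepsilon$-score model* if
$$\frac1n\Big(\mathbb E\|\nabla V(Z)-\nabla f(Z)\|_F^2\Big)^{1/2}+\frac{1+\sup\|\nabla^2f\|_{\rm op}}{\sqrt n}\le\varepsilon .\tag{4.4}$$
Given such an $f$, write
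$$H=H_f(Y),\qquad \widehat H=|H|+\varepsilon I,\qquad \Gamma_s=(\widehat H+sI)^{-1}.$$

**Theorem 4.3 (Gaussian approximation of the posterior).** *Let $f$ be an $\varepsilon$-score model. Regularity is not assumed. For all $s\ge0$,*
$$\mathbb E\,\mathrm{KL}\big(P_{x\mid Y,y}\,\big\|\,\mathcal N(\Gamma_sy,\Gamma_s)\big)\le C\varepsilon n .\tag{4.5}$$
*Furthermore,*
$$\Big|I(x;Y)-\frac12\mathbb E\log\det\widehat H\Big|\le C\varepsilon n .\tag{4.6}$$

If $V$ has a bounded Hessian, one can take $f=V$, and both errors are $O(\sqrt n)$. For rougher noise, the next result supplies a score model. It also allows us to replace the data by pure noise.

**Proposition 4.4.** *If $J(Z)=O(n^2)$ and (R3) holds, there are $\varepsilon_n$-score models $f$ with $\varepsilon_n\to0$. If the noise is regular, they can be chosen so that*
$$\mathbb E\|H_f(Y)-H_V(Z)\|_F=o(\sqrt n),\tag{4.7}$$
*and moreover $\mathbb E\|H_V(Z)\|_F=O(\sqrt n)$.*

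These two results are proved in Appendices B and C. Theorem 4.1 and Corollary 4.2 are deduced in Appendix E.

## 5 Spectral estimator

Let $f$ be an $\varepsilon$-score model, and let $(\lambda_i,\phi_i)$ be orthonormal eigenpairs of $H=H_f(Y)$. For a window size $\eta\in[\varepsilon,1]$, define
$$\Pi=\sum_{|\lambda_i|\le\eta}\phi_i\phi_i^\top,\qquad R=\sum_{\lambda_i>\eta}\lambda_i^{-1}\phi_i\phi_i^\top,\qquad \widehat M=(N-\operatorname{tr}R)\,\Pi .$$
Let $\Pi_k$ be $\Pi$ plus the projector onto the eigenvectors of the $k$ smallest eigenvalues above $\eta$, or all of them if there are fewer than $k$. When side information is available, set $\hat x=(\hat u,\hat v)=\Gamma_sy$.

Let $M=\mathbb E[xx^\top\mid Y]$. Its blocks are the Bayes estimators of $uu^\top$, $uv^\top$ and $vv^\top$. We write $\|\cdot\|_*$ for the nuclear norm.

**Theorem 5.1.** *Let $f$ be an $\varepsilon$-score model.*

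(a) *We have $\mathbb E\operatorname{rank}\Pi\le C\eta n$ and*
$$\mathbb E\|M-\Pi M\Pi-R\|_*+\mathbb E\|M-\Pi M\Pi\|_F\le C\varepsilon n/\eta .$$

(b) *For every $k$ and every $Y$-measurable orthogonal projector $P$ of rank at most $k$,*
$$\mathbb E|Px|^2\le\mathbb E|\Pi_kx|^2+C\varepsilon n/\eta .$$

(c) *On the event that the window contains at most one eigenvalue, $\widehat M$ approximates the Bayes estimator:*
$$\mathbb E\big[\mathbf 1\{\operatorname{rank}\Pi\le1\}\,\|M-\widehat M\|_F\big]\le C\varepsilon n/\eta .$$

(d) *For every $s\ge\varepsilon$,*
$$\mathbb E\big|\hat x-\mathbb E[x\mid Y,y]\big|^2\le \frac{C\varepsilon n}{s},\qquad \mathbb E\big\|\hat u\hat v^\top-\mathbb E[uv^\top\mid Y,y]\big\|_F\le Cn\sqrt{\frac\varepsilon s}.$$

Both $|x|^2$ and $\|uv^\top\|_F$ have order $n$. Hence these errors are negligible once $\eta\gg\varepsilon$, respectively $s\gg\varepsilon$. If $V$ has a bounded Hessian, part (a) places the Bayes estimator in an explicit subspace of dimension $n^{1/2+o(1)}$. Part (d) then needs side information of strength only $n^{-1/2+o(1)}$.

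**Remark (Assumptions).** The event in (c) can be checked on the data. We do not claim that it always occurs, and the example in Section 4 shows that it need not. All the estimators run in polynomial time given the first two derivatives of $f$ at $Y$. The first term in (4.4) is the usual score matching error, so $f$ may be fitted on noise samples. The particular $f$ of Proposition 4.4 need not be efficiently computable.

The next result concerns noise with unknown parameters.

**Corollary 5.2.** *Let $(\theta,Z)$ be independent of $x$, with $\mathbb E\|Z\|_F^2<\infty$. Suppose that, given $\theta$, the noise has a $C^2$ density $e^{-V_\theta}$ with $\|\nabla^2V_\theta\|_{\rm op}\le K$. If $I(\theta;Z)=o(n^2)$, then*
$$I(x;Y\mid\theta)=I(x;Y)+o(n).$$
*Moreover, there is an $f$ not depending on $\theta$ for which Theorems 4.3 and 5.1 hold with $\varepsilon\to0$, even when the posterior and the competing projectors may use $\theta$.*

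This covers well-conditioned Gaussian covariances drawn from any family of size $\exp(o(n^2))$. The unknown parameter may therefore carry far more information than the signal.

**Examples.** Let $\Xi,\Xi_0,\Sigma$ be covariance matrices with spectra in a fixed compact subset of $(0,\infty)$. In each example $V$ has a bounded Hessian, so we take $f=V$.

*Doubly heteroscedastic Gaussian noise.* For $Z=\Xi^{1/2}W\Sigma^{1/2}$,
$$\nabla V(Y)=\Xi^{-1}Y\Sigma^{-1},\qquad L^u_V=\operatorname{tr}(\Sigma^{-1})\,\Xi^{-1},\qquad L^v_V=\operatorname{tr}(\Xi^{-1})\,\Sigma^{-1}.$$
Thus $H$ is singular exactly when
$$a(I+a^2L_V^u)^{-1/2}\,\nabla V(Y)\,(I+a^2L_V^v)^{-1/2}$$
has singular value $1$. By the fixed point equations of [34], this matrix agrees asymptotically with the pre-processed matrix $A^*$ derived there from message passing.

*Non-Gaussian entries.* Replace the entries of $W$ by i.i.d. variables $\widetilde W_{ij}$ with density $e^{-\varphi}$, where $\varphi''$ is bounded and continuous. Let $F=\mathbb E\varphi'^2=\mathbb E\varphi''$. Then
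$$\nabla V(Z)=\Xi^{-1/2}\varphi'(\widetilde W)\Sigma^{-1/2}.$$
By the law of large numbers, the partial traces are asymptotically $F$ times those above. Lindeberg's replacement argument [7] then shows that $\rho$ is that of the Gaussian model at signal-to-noise ratio $F\gamma$.

*An estimated covariance.* Let $Z=\Xi^{1/2}W\Sigma^{1/2}$ with $\Sigma$ known and $\Xi$ unknown. Suppose that $\nu\ge n$ independent $\mathcal N(0,\Xi)$ vectors have sample covariance $\Xi_0$. Under the Jeffreys prior, $\Xi$ is then inverse Wishart. Integrating it out gives
$$V(Y)=\frac{\nu+d}2\log\det(\nu\Xi_0+Y\Sigma^{-1}Y^\top)+\text{const}.$$
Set
$$\widehat\Xi=\frac{\nu\Xi_0+Y\Sigma^{-1}Y^\top}{\nu+d},\qquad \Theta=\Big(\Sigma+\frac{Y^\top\Xi_0^{-1}Y}{\nu}\Big)^{-1}.$$
The gradient is $G=\widehat\Xi^{-1}Y\Sigma^{-1}$. The Hessian is the bounded operator $B\mapsto\widehat\Xi^{-1}B\Theta-GB^\top G/(\nu+d)$. Hence
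$$L^u_V=\operatorname{tr}(\Theta)\,\widehat\Xi^{-1}-\frac{GG^\top}{\nu+d},\qquad L^v_V=\operatorname{tr}(\widehat\Xi^{-1})\,\Theta-\frac{G^\top G}{\nu+d}.$$
The optimal matrix is therefore not the plug-in version of the first example. It pools the two estimates of $\Xi$, and in the diagonal blocks it also replaces the known $\Sigma^{-1}$ by $\Theta$.

**Proof strategy.** Since the posterior score is close to $-Hx$, integration by parts gives $HM\approx I$. Thus $M\approx H^{-1}$ away from the near-kernel. The trace of $M$ is close to $N$, so the energy not accounted for by $H^{-1}$ must lie in the near-kernel. This also explains the formula for $q$. Details are in Appendix D.

## 6 Concluding remarks

For Gaussian priors, one matrix determines the information-theoretic limits and the optimal spectral method under essentially any additive noise. The freedom in the noise absorbs two extensions. Correlated Gaussian priors reduce to (3.1) by multiplying $Y$ on both sides. For a signal of rank $r$, the chain rule writes the mutual information as a sum of $r$ rank-1 terms, in which the remaining spikes are part of the noise.

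Two questions remain open. The first concerns non-Gaussian priors, since our main identity integrates by parts against the prior. The second is whether a natural condition on the noise, such as strong log-concavity, makes the matrix MMSE continuous at $s=0$.

# Appendix

**Notation.** We write $|\cdot|$ for the Euclidean norm of a vector and $\langle\cdot,\cdot\rangle$ for the Frobenius inner product. Functions of symmetric matrices are defined spectrally, and $H_-=\max(-H,0)$. For symmetric $A,B$ and Lipschitz $g$, we use the standard bound
$$\|g(A)-g(B)\|_F\le\operatorname{Lip}(g)\,\|A-B\|_F .$$

## A Proof of Proposition 3.1

(a) Conditions (R1) and (R2) are immediate. Let $Z'=Z+n^{-1/10}W$. By Lemma F.1(b),
$$J(Z)-J(Z')\le\mathbb E\|\nabla V(Z)-\nabla V(Z')\|_F^2\le K^2n^{-1/5}nd .$$

(b) Let $Z_t=Z^0+\sqrt t\,W$ have density $e^{-V_t}$. Lemma F.1(a) gives (R1) for $t\ge t_0$. The function $t\mapsto J(Z_t)$ is nonincreasing and at most $nd/t$. With $h=n^{-1/5}$, this and Lemma F.1(c) give
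$$\int_{t_0}^\infty\big(J(Z_t)-J(Z_{t+h})\big)\,dt\le\frac{h\,nd}{t_0},\qquad \int_{t_0}^\infty\mathbb E\|\nabla^2V_t(Z_t)\|_F^2\,dt\le\frac{nd}{t_0}.$$
Let $T_n$ be the set where the first integrand exceeds $n^{-1/10}nd$ or the second exceeds $n^{1/10}nd$. Markov's inequality bounds its measure as claimed. Outside $T_n$, conditions (R2) and (R3) hold. ∎

## B Proof of Theorem 4.3

The posterior density $p(x\mid Y)$ is proportional to $\exp(-|x|^2/2-V(Y-a\,uv^\top))$. At the true signal, its score is
$$\nabla_x\log p(x\mid Y)=-x+a\big(\nabla V(Z)v,\ \nabla V(Z)^\top u\big).$$
This is square integrable because $J(Z)<\infty$. Define the residual
$$r=\nabla_x\log p(x\mid Y)+Hx .$$

**Lemma B.1 (The posterior score is almost linear).** $\mathbb E|r|^2\le C\varepsilon^2n$.

*Proof.* Let $\kappa=\sup\|\nabla^2f\|_{\rm op}$. Condition on $(u,Z)$, and consider the matrix-valued function
$$h(v)=\nabla f(Z+a\,uv^\top)-\nabla f(Z).$$
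By the chain rule,
$$\frac{\partial h_{ij}}{\partial v_l}=a\sum_k\partial_{ij}\partial_{kl}f(Y)\,u_k,\qquad\text{so}\qquad\sum_j\frac{\partial h_{ij}}{\partial v_j}=a\,(L^u_f(Y)u)_i .$$
The first block of $r$ is
$$r_u=a\nabla V(Z)v-a\nabla f(Y)v+a^2L_f^u(Y)u .$$
It can therefore be written as
$$r_u=a\big(\nabla V(Z)-\nabla f(Z)\big)v-a\,w,\qquad w_i=\sum_j\Big(h_{ij}v_j-\frac{\partial h_{ij}}{\partial v_j}\Big).$$

Each $w_i$ is a Gaussian divergence in $v$. We have $\|h\|_F\le\kappa a|u||v|$ and $\|\partial h/\partial v_l\|_F\le\kappa a|u|$. Apply Lemma F.2 with the standard Gaussian density to each row of $h$, and sum over rows:
$$\mathbb E|w|^2\le\mathbb E\|h\|_F^2+\sum_{l=1}^d\mathbb E\Big\|\frac{\partial h}{\partial v_l}\Big\|_F^2\le2\kappa^2a^2nd .$$
Since $v$ is independent of $Z$, condition (4.4) gives
$$\mathbb E|r_u|^2\le2a^2\,\mathbb E\|\nabla V(Z)-\nabla f(Z)\|_F^2+4\kappa^2a^4nd\le C\varepsilon^2n .$$
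The second block is handled by exchanging $u$ and $v$. ∎

**Lemma B.2.** *Let $\Delta=\mathbb E[rx^\top\mid Y]$ and $D=\widehat H-H=2H_-+\varepsilon I$. Let $N_-$ be the number of nonpositive eigenvalues of $H$. Then*
$$HM=I+\Delta,\qquad N_-+\operatorname{tr}(H_-M)\le\|\Delta\|_*,\tag{B.1}$$
$$\mathbb E\|\Delta\|_*\le C\varepsilon n,\qquad\mathbb E[x^\top Dx]\le C\varepsilon n .\tag{B.2}$$

*Proof.* For almost every $Y$, the posterior has finite second moment and finite Fisher information. Integration by parts gives
$$\mathbb E[\nabla_x\log p(x\mid Y)\,x^\top\mid Y]=-I .$$
Since $H$ is a function of $Y$, this is the identity in (B.1).

Multiply that identity by $P_0=\mathbf 1\{H\le0\}$ and take the trace. We obtain $-\operatorname{tr}(H_-M)=N_-+\operatorname{tr}(P_0\Delta)$, which gives the inequality in (B.1).

By Lemma B.1, $\mathbb E\|\Delta\|_*\le\mathbb E|r||x|\le C\varepsilon n$. Finally, $\mathbb E[x^\top Dx]=2\mathbb E\operatorname{tr}(H_-M)+\varepsilon N$. ∎

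*Proof of Theorem 4.3.* Note that $\nabla_x\log p(x\mid Y)+\widehat Hx=r+Dx$. The matrices $D$ and $\widehat H$ commute, and they satisfy $0\preceq D\preceq2\widehat H$ and $\widehat H\succeq\varepsilon I$. By Lemma F.4,
$$\mathbb E\,\mathrm{KL}\big(P_{x\mid Y}\,\|\,\mathcal N(0,\widehat H^{-1})\big)\le\frac12\mathbb E\big|\widehat H^{-1/2}(r+Dx)\big|^2\le\frac{\mathbb E|r|^2}{\varepsilon}+2\mathbb E[x^\top Dx]\le C\varepsilon n .\tag{B.3}$$

Under the prior $\mathcal N(0,\widehat H^{-1})$, the posterior of $x$ given $y$ is $\mathcal N(\Gamma_sy,\Gamma_s)$. By the chain rule for relative entropy, the left side of (4.5) is thus at most the left side of (B.3). This proves (4.5).

Next, $I(x;Y)=\mathbb E\,\mathrm{KL}(P_{x\mid Y}\|\mathcal N(0,I))$. Hence the left side of (B.3) equals
$$I(x;Y)-\frac12\mathbb E\log\det\widehat H+\frac12\big(\mathbb E[x^\top\widehat Hx]-N\big).$$
The log-determinant is integrable because $\widehat H\succeq\varepsilon I$ and $H$ is square integrable. By Lemma B.2,
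$$\mathbb E[x^\top\widehat Hx]=N+\mathbb E\operatorname{tr}\Delta+\mathbb E[x^\top Dx]=N+O(\varepsilon n).$$
Since relative entropy is nonnegative, (4.6) follows. ∎

## C Proof of Proposition 4.4

Set $\tau=\frac12n^{-1/5}$ and $\beta=\frac14n^{-1/4}$, so that $\beta\le\tau/2$ and $\beta/\tau\to0$. Let $W'$ be an independent copy of $W$, and define
$$Z_1=Z+\sqrt\tau\,W,\qquad Z_2=Z_1+\sqrt\tau\,W' .$$
Write $e^{-V_i}$ for the density of $Z_i$, and $J_i=J(Z_i)$. Then $J_2\le J_1\le J(Z)$, and (R3) says that $J(Z)-J_2=o(n^2)$.

**Step 1: sup-convolution.** Define
$$f_1(z)=\sup_w\Big\{V_1(w)-\frac{\|w-z\|_F^2}{2\beta}\Big\}.$$
Since $\nabla^2V_1\preceq I/\tau$, the objective is strongly concave. Its maximizer solves $z=w-\beta\nabla V_1(w)$. The Jacobian of the right side is at least $I/2$, so the maximizer depends smoothly on $z$. We obtain
$$\nabla f_1(z)=\frac{w-z}\beta=\nabla V_1(w),\qquad\nabla^2f_1(z)=\frac{(I-\beta\nabla^2V_1(w))^{-1}-I}{\beta}.$$
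In particular, $\|\nabla^2f_1\|_{\rm op}\le1/\beta$.

Put $g=\nabla V_1(z)$ and $p=\nabla f_1(z)$, so that $w=z+\beta p$. The bound on $\nabla^2V_1$ gives $\langle p-g,p\rangle\le(\beta/\tau)\|p\|_F^2$, whence $\|p\|_F\le2\|g\|_F$. It also gives
$$f_1(z)-V_1(z)\le\beta\langle g,p\rangle+\frac{\beta^2}{2\tau}\|p\|_F^2-\frac\beta2\|p\|_F^2 .$$
Rearranging,
$$\|g-p\|_F^2\le\Big(1+\frac{4\beta}\tau\Big)\|g\|_F^2-\frac2\beta\big(f_1(z)-V_1(z)\big).\tag{C.1}$$

**Step 2: a lower bound on $f_1-V_1$.** Let $\xi=\nabla V_2(Z_2)$, and let $\varphi_\tau$ be the density of $\sqrt\tau\,W$. We claim that
$$\mathbb E\left[e^{V_1(Z_1)-V_1(Z_1+\beta\xi)}\,\frac{\varphi_\tau(Z_2-Z_1-\beta\xi)}{\varphi_\tau(Z_2-Z_1)}\right]=1 .$$
Indeed, the joint density of $(Z_1,Z_2)$ is $e^{-V_1(z_1)}\varphi_\tau(z_2-z_1)$, and $\xi$ depends only on $z_2$. The claim follows by translating $z_1$ for each fixed $z_2$.

By Lemma F.1(a), $\mathbb E[Z_2-Z_1\mid Z_2]=\tau\xi$. Jensen's inequality now gives
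$$\mathbb E\big[V_1(Z_1+\beta\xi)-V_1(Z_1)\big]\ge\frac{\mathbb E\big[2\beta\langle Z_2-Z_1,\xi\rangle-\beta^2\|\xi\|_F^2\big]}{2\tau}=\Big(\beta-\frac{\beta^2}{2\tau}\Big)J_2 .$$
The expectation on the left is well defined, since the Hessian bound dominates its integrand from above by an integrable variable.

Take $w=Z_1+\beta\xi$ in the definition of $f_1(Z_1)$. This yields
$$\frac2\beta\,\mathbb E[f_1(Z_1)-V_1(Z_1)]\ge\Big(1-\frac\beta\tau\Big)J_2 .$$
Together with (C.1),
$$\mathbb E\|\nabla V_1(Z_1)-\nabla f_1(Z_1)\|_F^2\le J_1-J_2+\frac{5\beta}\tau J(Z).\tag{C.2}$$

**Step 3: the score model.** Let $f(z)=\mathbb Ef_1(z+\sqrt\tau\,W)$. Then
$$\|\nabla^2f\|_{\rm op}\le1/\beta=o(\sqrt n),\qquad \nabla f(Z)=\mathbb E[\nabla f_1(Z_1)\mid Z].$$
Lemma F.1(b) states that $\nabla V_1(Z_1)=\mathbb E[\nabla V(Z)\mid Z_1]$. By Jensen's inequality, the Pythagorean identity and (C.2),
$$\mathbb E\|\nabla V(Z)-\nabla f(Z)\|_F^2\le\mathbb E\|\nabla V(Z)-\nabla f_1(Z_1)\|_F^2\le J(Z)-J_2+\frac{5\beta}\tau J(Z)=o(n^2).\tag{C.3}$$
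This proves the first assertion. It applies to regular noise, for which $J(Z)\le Knd$ by Lemma F.3.

**Step 4: from $Y$ to $Z$.** Gaussian integration by parts gives
$$L^u_f(z)=\tau^{-1/2}\,\mathbb E\big[W\,\nabla f_1(z+\sqrt\tau W)^\top\big].$$
Since $\mathbb E\|W\|_{\rm op}\le C\sqrt n$, this map is Lipschitz in Frobenius norm with constant $C\sqrt n/(\beta\sqrt\tau)$. The same holds for $L^v_f$. Also $\nabla f$ is $(1/\beta)$-Lipschitz and $\mathbb E\|Y-Z\|_F\le C\sqrt n$. Hence
$$\mathbb E\|H_f(Y)-H_f(Z)\|_F\le\frac C{\beta\sqrt\tau}=O(n^{7/20}).\tag{C.4}$$

**Step 5: from $f$ to $V$.** Assume that the noise is regular. Let $\psi\in C^2$ have square integrable gradient and Hessian under the law of $Z$.

For a pair $(i,k)$, apply Lemma F.2 to the coordinates in row $i$, with $h_{ij}=\partial_{kj}\psi$. The resulting divergence is the $(i,k)$ entry of $\nabla V\nabla\psi^\top-L^u_\psi$. Summing over $(i,k)$, with all functions evaluated at $Z$, gives
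$$\mathbb E\|\nabla V\nabla\psi^\top-L^u_\psi\|_F^2\le Kn\,\mathbb E\|\nabla\psi\|_F^2+\mathbb E\|\nabla^2\psi\|_F^2 .$$
By Lemma F.3 and the Cauchy–Schwarz inequality,
$$\mathbb E\|L^u_\psi\|_F\le C\sqrt n\,\big(\mathbb E\|\nabla\psi\|_F^2\big)^{1/2}+\big(\mathbb E\|\nabla^2\psi\|_F^2\big)^{1/2}.\tag{C.5}$$
The same bound holds for $L^v_\psi$.

For $\psi=V$, the right side of (C.5) is $O(n^{3/2})$. Thus $\mathbb E\|H_V(Z)\|_F=O(\sqrt n)$.

For $\psi=V-f$, the right side is $o(n^{3/2})$. This uses (C.3), (R2) and $\|\nabla^2f\|_F^2\le nd/\beta^2=O(n^{5/2})$. Using (C.3) again for the off-diagonal blocks, we get $\mathbb E\|H_V(Z)-H_f(Z)\|_F=o(\sqrt n)$. With (C.4), this proves (4.7). ∎

## D Analysis of the spectral estimator

### D.1 Proof of Theorem 5.1

(a) Multiply $HM=I+\Delta$ by $\Pi$ and take the trace. This gives
$$\operatorname{rank}\Pi\le\eta\operatorname{tr}M+\|\Delta\|_*,\tag{D.1}$$
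whose expectation is at most $C\eta n$.

Let $R'=\sum_{|\lambda_i|>\eta}\lambda_i^{-1}\phi_i\phi_i^\top$. Multiplying the same identity by $R'$ gives $(I-\Pi)M=R'+R'\Delta$. Therefore
$$M-\Pi M\Pi=(I-\Pi)M+\big((I-\Pi)M\Pi\big)^\top=R'+R'\Delta+(R'\Delta\Pi)^\top .$$
We have $\|R'\|_{\rm op}\le1/\eta$. By (B.1), we also have $\|R'-R\|_*\le N_-/\eta\le\|\Delta\|_*/\eta$. Thus
$$M=\Pi M\Pi+R+E,\qquad\|E\|_*\le3\|\Delta\|_*/\eta .\tag{D.2}$$
With (B.2), this proves the bound in nuclear norm.

Taking traces in (D.2) gives $\mathbb E\operatorname{tr}R\le Cn$. Since $\|R\|_F^2\le\operatorname{tr}R/\eta$ and $\varepsilon\ge n^{-1/2}$,
$$\mathbb E\|R\|_F\le C\sqrt{n/\eta}\le C\varepsilon n/\eta .$$
This proves the bound in Frobenius norm.

(b) Let $\sigma_k$ be the sum of the $k$ largest eigenvalues of $R$. By (D.2),
$$\operatorname{tr}(PM)\le\operatorname{tr}(\Pi M)+\sigma_k+\|E\|_*\le\operatorname{tr}(\Pi_kM)+2\|E\|_* .\tag{D.3}$$
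Take expectations.

(c) If $\operatorname{rank}\Pi\le1$, then $\Pi M\Pi=\operatorname{tr}(\Pi M)\,\Pi$. By (D.2),
$$\big|\operatorname{tr}(\Pi M)-(N-\operatorname{tr}R)\big|\le|\operatorname{tr}M-N|+\|E\|_* .$$
Moreover, $\mathbb E|\operatorname{tr}M-N|\le\mathbb E\big||x|^2-N\big|\le\sqrt{2N}$. Combine these bounds with (a).

(d) By (4.5) and Lemma F.4, we can couple $x$ with a vector $\tilde x=(\tilde u,\tilde v)$ whose conditional law given $(Y,y)$ is $\mathcal N(\hat x,\Gamma_s)$, in such a way that
$$\mathbb E|x-\tilde x|^2\le C\varepsilon n/s .\tag{D.4}$$
Jensen's inequality gives the first bound.

Since $s\ge\varepsilon$, we also have $\mathbb E\operatorname{tr}\Gamma_s\le\mathbb E|\tilde x|^2\le Cn$. By Cauchy–Schwarz,
$$\mathbb E\|uv^\top-\tilde u\tilde v^\top\|_F\le Cn\sqrt{\varepsilon/s}.$$
The conditional mean of $\tilde u\tilde v^\top$ is $\hat u\hat v^\top$ plus a block of $\Gamma_s$. Finally,
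$$\mathbb E\|\Gamma_s\|_F\le(\mathbb E\operatorname{tr}\Gamma_s/s)^{1/2}\le C\sqrt{n/s}\le Cn\sqrt{\varepsilon/s}.$$
This gives the second bound. ∎

### D.2 Proof of Corollary 5.2

Let $Z_t=Z+\sqrt t\,W$. Write $J(\cdot\mid\theta)$ for the conditional Fisher information averaged over $\theta$. De Bruijn's identity [29] gives
$$-\frac d{dt}I(\theta;Z_t)=\frac12\big(J(Z_t\mid\theta)-J(Z_t)\big).$$
Set $\tau=\max\{n^{-1/5},\sqrt{I(\theta;Z)}/n\}$, which tends to $0$. For some $t\in[\tau,2\tau]$,
$$J(Z_t\mid\theta)-J(Z_t)\le2I(\theta;Z)/\tau=o(n^2).$$
As in Appendix A, $J(Z\mid\theta)-J(Z_t\mid\theta)\le K^2t\,nd=o(n^2)$. Thus all terms of the chain
$$J(Z_t)\le J(Z+n^{-1/10}W)\le J(Z)\le J(Z\mid\theta)$$
agree up to $o(n^2)$, and they are at most $Knd$.

Proposition 4.4 therefore provides a score model $f$ for the unconditional law of $Z$. Since $\nabla V(Z)=\mathbb E[\nabla V_\theta(Z)\mid Z]$,
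$$\mathbb E\|\nabla V_\theta(Z)-\nabla V(Z)\|_F^2=J(Z\mid\theta)-J(Z)=o(n^2).$$
So (4.4) holds with a common $\varepsilon\to0$ for both $V$ and $V_\theta$, where the expectation includes $\theta$.

The proofs in Appendices B and D.1 use (4.4) only in this averaged form. They therefore apply with conditioning on $(Y,\theta)$ in place of $Y$. The matrix $\widehat H$ is the same in both cases, so (4.6) gives the claim on mutual information. ∎

## E Proofs of Theorem 4.1 and Corollary 4.2

Take $f$ and $\varepsilon=\varepsilon_n\to0$ from Proposition 4.4. By (4.7), the expected spectral distribution of $H=H_f(Y)$ also tends to $\rho$. Its first absolute moment is bounded.

Since $\widehat HM=I+\Delta+DM$ and $\Gamma_s\widehat H=I-s\Gamma_s$,
$$\operatorname{tr}M-s\operatorname{tr}(\Gamma_sM)=\operatorname{tr}\Gamma_s+\operatorname{tr}(\Gamma_s\Delta)+\operatorname{tr}(\Gamma_sDM).$$
We have $\|\Gamma_s\|_{\rm op}\le1/(s+\varepsilon)$ and $0\preceq\Gamma_sD\preceq D/(s+\varepsilon)$. By (B.2), for all $s\ge0$,
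$$\mathbb E\operatorname{tr}\Gamma_s+s\,\mathbb E[x^\top\Gamma_sx]=N+O\Big(\frac{\varepsilon n}{s+\varepsilon}\Big).\tag{E.1}$$

**Properties of $\rho$.** Lemma B.2 gives $\mathbb EN_-=o(n)$, so $\rho$ has no mass on $(-\infty,0)$. For fixed $s>0$, it follows that
$$\frac1N\mathbb E\operatorname{tr}\Gamma_s\to m(s):=\int\frac{d\rho(\lambda)}{\lambda+s},\qquad\frac sN\mathbb E[x^\top\Gamma_sx]\to1-m(s).\tag{E.2}$$
The second limit shows that $m(s)\le1$. Letting $s\downarrow0$, we see that $\rho$ has no atom at $0$ and that $\int\lambda^{-1}d\rho\le1$.

**Proof of (4.1).** At $s=0$, equation (E.1) gives $\mathbb E\operatorname{tr}\widehat H^{-1}\le Cn$. Hence
$$0\le\mathbb E\log\det(\widehat H+sI)-\mathbb E\log\det\widehat H\le Csn .$$
For fixed $s>0$, weak convergence and the first moment bound give
$$\frac1N\mathbb E\log\det(\widehat H+sI)\to\int\log(\lambda+s)\,d\rho(\lambda).$$
Apply (4.6), and let $s\downarrow0$ by monotone convergence.

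**Proof of (4.2).** Subtracting the conditional mean given $(Y,y)$ is a contraction in $L^2$. The coupling (D.4) therefore gives
$$\Big|\big(\mathbb E|x-\mathbb E[x\mid Y,y]|^2\big)^{1/2}-(\mathbb E\operatorname{tr}\Gamma_s)^{1/2}\Big|=o(\sqrt n).$$
Now use (E.2).

**Proof of (4.3).** By (D.4), $|\tilde u|^2=n+o_{\mathbb P}(n)$. Given $(Y,y)$, the variable $|\tilde u|^2$ has mean $|\hat u|^2+\sum_{i\le n}(\Gamma_s)_{ii}$. Its conditional variance is at most $4|\hat u|^2/s+2n/s^2$, which is $O_{\mathbb P}(n)$. Moreover, (4.7) gives $\mathbb E\|\Gamma_s-G_s\|_F=o(\sqrt n)$. Hence
$$|\hat u|^2/n=q_u(s)+o_{\mathbb P}(1),$$
and likewise $|\hat v|^2/d=q_v(s)+o_{\mathbb P}(1)$. By Theorem 5.1(d),
$$\frac1{nd}\big\|\mathbb E[uv^\top\mid Y,y]\big\|_F^2=q_u(s)q_v(s)+o_{\mathbb P}(1).$$
The left side is bounded in $L^2$ by Jensen's inequality, and $q_u(s),q_v(s)$ are bounded. We may therefore take expectations. Since $\mathbb E\|uv^\top\|_F^2=nd$, this gives (4.3). ∎

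**Proof of Corollary 4.2.** Fix $b\in(0,1)$.

For the upper bound, take $\eta=\sqrt b$ and $s=\sqrt\eta$. For $k\le bN$, we have $\sigma_k\le bN/\eta$ in (D.3). Also
$$\Pi\preceq\Big(1+\frac{\eta+\varepsilon}s\Big)s\Gamma_s .$$
By (E.2),
$$\limsup_{n\to\infty}\ \sup_{P\in\mathcal P_b}\frac1N\mathbb E|Px|^2\le(1+\sqrt\eta)(1-m(s))+\sqrt b .$$

For the lower bound, take $\eta=b^2$ and $s=\eta^2$. By (D.1), $\operatorname{rank}\Pi\le bN$ with probability tending to $1$. Use $P=\Pi$ on this event and $P=0$ otherwise. Since $s\Gamma_s\preceq\Pi+(s/\eta)I$ and $|x|^2/N$ is bounded in $L^2$,
$$\liminf_{n\to\infty}\frac1N\mathbb E|Px|^2\ge1-m(s)-\eta .$$

Both bounds tend to $q$ as $b\downarrow0$. The last assertion follows by taking $P$ to be the projector onto the span of the estimator. ∎

## F Auxiliary lemmas

**Lemma F.1 (Gaussian smoothing).** *Let $Z$ be any random $n\times d$ matrix, and let $Z_t=Z+\sqrt t\,W$ have density $e^{-V_t}$.*

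(a) *We have $\nabla V_t(Z_t)=t^{-1/2}\mathbb E[W\mid Z_t]$ and $\nabla^2V_t(Z_t)=t^{-1}(I-\operatorname{Cov}(W\mid Z_t))$. In particular, $J(Z_t)\le nd/t$ and $\nabla^2V_t\preceq I/t$.*

(b) *If $Z$ has a $C^1$ density $e^{-V}$ and $J(Z)<\infty$, then $\nabla V_t(Z_t)=\mathbb E[\nabla V(Z)\mid Z_t]$. Hence*
$$J(Z)-J(Z_t)=\min_g\mathbb E\|\nabla V(Z)-g(Z_t)\|_F^2 .$$

(c) *For $t_0>0$, we have $\int_{t_0}^\infty\mathbb E\|\nabla^2V_t(Z_t)\|_F^2\,dt\le nd/t_0$.*

*Proof.* Parts (a) and (b) follow by differentiating either factor of the convolution.

For bounded $Z$, part (c) follows from (a) and the classical identity [32]
$$\frac d{dt}J(Z_t)=-\mathbb E\|\nabla^2V_t(Z_t)\|_F^2 .$$
In general, condition on $\|Z\|_F\le\ell$ and let $\ell\to\infty$. The densities of $Z_t$ and their derivatives converge pointwise, so Fatou's lemma applies. ∎

**Lemma F.2 (Variance of a divergence, cf. [6, 30]).** *Let $X$ have density $e^{-U}$ on $\mathbb R^m$, with $U\in C^2$ and $\nabla^2U\preceq K'I$ for some $K'\ge0$. Let $S\subset\{1,\dots,m\}$. Let $h:\mathbb R^m\to\mathbb R^S$ be $C^1$, with $h(X)$ and its derivatives square integrable. Then*
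$$\mathbb E\Big(\sum_{\alpha\in S}(h_\alpha\partial_\alpha U-\partial_\alpha h_\alpha)\Big)^2\le K'\,\mathbb E|h|^2+\mathbb E\sum_{\alpha,\alpha'\in S}(\partial_\alpha h_{\alpha'})^2 .$$

*Proof.* Denote the sum on the left by $\delta(h)$. First let $h$ be smooth and compactly supported. For $C^1$ functions $\psi$, integration by parts gives
$$\mathbb E[\delta(h)\psi]=\mathbb E\sum_{\alpha\in S}h_\alpha\partial_\alpha\psi .$$
Also,
$$\partial_{\alpha'}\delta(h)=\delta(\partial_{\alpha'}h)+\sum_{\alpha\in S}h_\alpha\,\partial_\alpha\partial_{\alpha'}U .$$
Integrating by parts twice, we obtain
$$\mathbb E\,\delta(h)^2=\mathbb E\sum_{\alpha,\alpha'\in S}\big(h_\alpha h_{\alpha'}\,\partial_\alpha\partial_{\alpha'}U+\partial_\alpha h_{\alpha'}\,\partial_{\alpha'}h_\alpha\big).$$
The Hessian bound and Cauchy–Schwarz give the claim.

Mollification extends it to compactly supported $C^1$ fields. For general $h$, multiply by cutoffs that increase to $1$ and whose gradients tend uniformly to $0$. Then apply Fatou's lemma. ∎

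**Lemma F.3 (The score is sub-Gaussian).** *Under (R1), $J(Z)\le Knd$ and $\mathbb E\|\nabla V(Z)\|_{\rm op}^2\le Cn$.*

*Proof.* For a fixed matrix $B$, Taylor's formula gives
$$1=\int e^{-V(z-B)}\,dz\ge\mathbb E\exp\Big(\langle B,\nabla V(Z)\rangle-\frac K2\|B\|_F^2\Big).$$
Thus $\langle B,\nabla V(Z)\rangle$ is sub-Gaussian with variance proxy $K\|B\|_F^2$. Taking $B$ to be a coordinate matrix gives the first bound.

For the second, take $B=pq^\top$, with $p$ and $q$ ranging over $1/4$-nets of the two unit spheres. There are at most $9^N$ such pairs. The operator norm is at most twice the maximum over them, so a union bound concludes the proof. ∎

**Lemma F.4 (Gross [13]; Talagrand [31]).** *Let $\pi=\mathcal N(m,A^{-1})$ with $A\succeq sI$ and $s>0$. Let $\mu$ be a positive $C^1$ probability density with finite second moment and finite Fisher information. Then*
$$\frac s2\,\mathcal W_2^2(\mu,\pi)\le\mathrm{KL}(\mu\|\pi)\le\frac12\int\big|A^{-1/2}\big(\nabla\log\mu(x)+A(x-m)\big)\big|^2\mu(x)\,dx,$$
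*where $\mathcal W_2$ is the quadratic Wasserstein distance.*
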